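# Proof of Feynman's hypothesis on the creation of a vortex ring from a travelling vortex pair in a periodic channel

Claude

*Autonomous unpublished manuscript*

**Feynman suggested that two oppositely polarized vortex lines in a superfluid can pinch together and release a closed vortex, which then travels on independently [1]. For the nonlinear Schrödinger equation (NLS), the evidence for the whole process has been numerical. The travelling pairs of Jones and Roberts [2] are unstable [3]. Infeld and Senatorski [4] saw them turn into rings that match the travelling solutions of [2], and Berloff and Roberts [5] also followed their breakup into rings. Rigorous results stop short of this. Enciso and Peralta-Salas [6] realize arbitrary reconnections, but on length and time scales so small that the equation is effectively linear, and with no travelling wave at either end. The filament laws proved in [7], [8] hold only before vortices meet. Here we prove the changeover for the full NLS, in an infinite channel with a suitable hexagonal periodic cross-section. We construct an exact travelling pair and an exact travelling ring. A slightly bent pair reconnects, and sound emission then forces the solution to be close to that ring for all but a small fraction of all later time.**

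We describe the condensate by the Gross–Pitaevskii form of the NLS, $i\hbar\psi_t=-(\hbar^2/2M)\nabla^2\psi+\kappa|\psi|^2\psi$, with $\kappa>0$. Remove the chemical potential, choose units in which the background density is $\rho=1+\varepsilon^2$, and pass to a frame moving along $z$ at the small speed $\varepsilon$. Then

$$2i\psi_t=G(\psi):=-\Delta\psi+2i\varepsilon\psi_z+2(|\psi|^2-\rho)\psi .\tag{1}$$

Stationary solutions of (1) are travelling waves. One of them is the planar dark soliton

$$S=T+i\varepsilon,\qquad T=\tanh z,\qquad s=\operatorname{sech}z .$$

The channel is $\Omega=\mathbb T\times\mathbb R$, where $\mathbb T$ is the $(x,y)$ plane modulo the vectors $(2\pi,2\pi/\sqrt3)$ and $(0,4\pi/\sqrt3)$. Transverse lengths are measured in units $1/k$, so that $\nabla=(k\partial_x,k\partial_y,\partial_z)$ and $\Delta=\nabla^2$. The number $k$, which is close to 1, is fixed below. All functions are even in $x$ and in $y$.

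Before stating the result, it helps to see the changeover in an explicit function. Consider

$$\psi=T+i\varepsilon(1-As),\qquad A=ae_1+be_2,\qquad e_1=\cos x,\quad e_2=2\cos\frac x2\cos\frac{\sqrt3\,y}{2},\tag{2}$$

with $a>0$, $b\ge0$. We identify $A$ with $(a,b)$. The vortices lie on $z=0$, $A=1$.

Now $A-1$ is quadratic in $\cos(x/2)$. Its one positive root is below 1 exactly when $a+2b\cos(\sqrt3y/2)>1$. The only critical values of $A$ that can be positive are $a\pm2b$. Thus the zeros of (2) are nondegenerate and form

$$\text{two opposite lines if } a-2b>1,\qquad \text{one ring if } a-2b<1<a+2b .\tag{3}$$

A line winds once around the period in $y$, and a ring is a contractible closed curve. The question is whether (1) drives $A$ from the first region to the second, and what happens afterwards.

Vortex states that branch off the dark soliton are known numerically in traps [9] and rigorously in planar strips [10], [11]. Our choice of a hexagonal cell is suggested by the competition between rolls and hexagons in pattern formation [12].

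Write $\langle f\rangle$ for the mean over $\mathbb T$, $\tilde f=f-\langle f\rangle$, and $\int f=\int\langle f\rangle\,dz$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the real $L^2$ product and norm, and put

$$\|f\|_H^2=\int\big(|\nabla f|^2+s^2|f|^2\big).$$

At $\varepsilon=0$, $k=1$, the real and imaginary parts of $G'(S)$ are

$$L_+=-\Delta+4-6s^2,\qquad L_-=-\Delta-2s^2 .$$

The operator $\ell=-\partial_z^2+4-6s^2$ has eigenfunctions $s^2$ and $Ts$, with eigenvalues 0 and 3, and continuum $[4,\infty)$. The operator $-\partial_z^2-2s^2$ has the eigenfunction $s$, with eigenvalue $-1$, and continuum $[0,\infty)$. The squared transverse wavenumbers are $0,1,3,4,\dots$, and the value 1 belongs to $e_1,e_2$.

Taking inverses on functions odd in $z$, define

$$U_A=L_+^{-1}(6ATs-2A^2Ts^2),\qquad \Phi_A=S-i\varepsilon As+\varepsilon^2U_A,$$

$$g_n=\tfrac43-4\big(Ts^2,(\ell+n)^{-1}Ts^2\big),\qquad \alpha=\frac14+\frac{g_4}8,\qquad \beta=\frac{g_1+g_3}2-\frac{g_4}4,\qquad p=\frac{15\pi}8 .$$

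The $g_n$ increase with $n$, and $g_0=1$ because $\ell(zs^2)=4Ts^2$. Since $\|Ts^2\|^2=4/15$ and $(Ts^2,\ell Ts^2)=32/35$, Jensen's inequality gives $g_4<6/5$. Hence $0<\alpha<0.4$ and $0.7<\beta<0.9$.

Fix any $a_L$ with $1<a_L<p/(2\beta)$. This range includes $1<a_L\le3.2$. Set

$$k^2=1-\mu\varepsilon^2,\qquad \mu=1+2\alpha a_L^2,$$

and let $a_R$ be the positive root of

$$(12\alpha+4\beta)a_R^2-pa_R=4\alpha a_L^2 .\tag{4}$$

Then $a_R>p/8.4>1/3$. By (3), $A_L=(a_L,0)$ describes a straight pair and $A_R=(a_R,a_R)$ describes a ring.

**Theorem.** *(i) For small $\varepsilon$, equation (1) has smooth stationary solutions of finite energy*

$$\Psi_L=\Phi_{A_L}+O(\varepsilon^3),\qquad \Psi_R=\Phi_{A_R}+O(\varepsilon^3),$$

*with errors measured in $C^1$ and in $\|\cdot\|_H$. The zero set of $\Psi_L$ is two straight, oppositely polarized lines. That of $\Psi_R$ is one ring.*

*Now fix any sufficiently small $\delta>0$ and any $\gamma>0$. Bend the pair by taking*

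$$\psi(0)=\Psi_L+\big(\Phi_{(a_L,\delta)}-\Phi_{A_L}\big)+\varepsilon^2f_0,\qquad f_0\in H^\infty,\quad \|f_0\|_{H^3}\le\delta^2 .\tag{5}$$

*There are $C$ and $\varepsilon_0$, depending only on $a_L,\delta,\gamma$, such that for $0<\varepsilon<\varepsilon_0$ every such solution is global and has the following properties.*

*(ii) Its entire zero set is two opposite lines at $t=0$, and one ring at some time $t\le C/\varepsilon$.*

*(iii) There are a phase $\theta(t)$, a shift $\xi(t)$ with $|\dot\xi|\le C\varepsilon^2$, and a set $\mathcal E$ of exceptional times such that*

$$\big\|e^{-i\theta}\psi(x,y,z+\xi,t)-\Psi_R\big\|_H\le\gamma\varepsilon\qquad\text{for all } t\ge0,\ t\notin\mathcal E .$$

*Every interval of length $\varepsilon^{-3}$ meets $\mathcal E$ in measure at most $C\varepsilon^{-2}$.*

*(iv) For $t\le\varepsilon^{-9/4}$, $t\notin\mathcal E$, the entire zero set is one ring. After the shift by $\xi$, it is within $\gamma$ of the ring of $\Psi_R$ in $C^1$.*

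The distance from $\Psi_L$ to $\Psi_R$ is of order $\varepsilon$, so $\gamma$ is a relative error. The exceptional times make up a fraction $O(\varepsilon)$ of all time in (iii), and $O(\varepsilon^{1/4})$ of the interval in (iv).

The proof runs as follows. The conservation laws trap $A$ in a potential well whose only equilibrium is $A_R$. Any motion in this well radiates sound, and the total amount of sound is bounded.

**The potential well.** Write $\phi=S+h$, $h=u+iv$, and

$$\eta=|\phi|^2-|S|^2=2Tu+2\varepsilon v+u^2+v^2 .$$

Then

$$G(\phi)=(-\Delta-2s^2)h+2i\varepsilon h_z+2\eta\phi .\tag{6}$$

If $u=\varepsilon^2U$ and $v=-\varepsilon As+\varepsilon^2V$, the leading part of $\eta/\varepsilon^2$ is

$$\eta_2=2TU-2As+A^2s^2 .$$

Let $q$ be the quadratic form of $L_-$. The energy at order $\varepsilon^4$ will turn out to be

$$K(A,U)=-2\mu\langle A^2\rangle+q(U)+\|\eta_2\|^2-4\int ATsU .$$

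Completing the square gives $K=W(A)+(U-U_A,L_+(U-U_A))$, where $L_+\ge0$ and

$$W=-2\mu\langle A^2\rangle+\|A^2s^2-2As\|^2-(U_A,L_+U_A).$$

Use $L_+(ATs)=4ATs$. The integrals of $s^2,s^3,s^4,T^2s^2,T^2s^3$ are $2,\frac\pi2,\frac43,\frac23,\frac\pi8$. If $(A^2)_n$ denotes the part of $A^2$ with squared wavenumber $n$, we find

$$W=2(1-\mu)\langle A^2\rangle-\tfrac{5\pi}4\langle A^3\rangle+\sum_ng_n\langle (A^2)_n^2\rangle .$$

Here $N:=\langle A^2\rangle=\frac12a^2+b^2$ and $\langle A^3\rangle=\frac32ab^2$. The sum equals

$$N^2+\tfrac18g_4(a^4+2b^4)+\tfrac12(g_1+g_3)(2a^2b^2+b^4).$$

Therefore

$$W(A)-W(A_L)=\alpha(a^2+2b^2-a_L^2)^2+b^2\big[\beta(2a^2+b^2)-pa\big],\tag{7}$$

$$bW_a-\tfrac12aW_b=b(a^2-b^2)(p-2\beta a).\tag{8}$$

Differentiating $K$ in the direction $e=e_1$ or $e_2$, at $U=U_A$, also gives

$$\int es\,\big[\mu As+2U_z+2\eta_2(1-As)\big]=-\tfrac12\,dW(A)e .\tag{9}$$

The point $A_L$ is a nondegenerate saddle, with $W_{aa}=8\alpha a_L^2$, $W_{ab}=0$ and $W_{bb}=-2a_L(p-2\beta a_L)$. The well

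$$\mathcal O=\{W<W(A_L),\ b>0\}$$

is thus nonempty. By (7) it is bounded, and $0<a<p/(2\beta)$ in it.

The well contains a minimum of $W$. By (8), any critical point in it has $a=b$, and then $W_a=0$ is equation (4). So *$A_R$ is the only critical point in $\mathcal O$*. Its Hessian eigenvalues relative to $da^2+2db^2$ are $(24\alpha+8\beta)a_R^2-pa_R$ and $2a_R(p-2\beta a_R)$, both positive.

**The two travelling waves.** As in [10], [11], we use a Lyapunov–Schmidt reduction. Let $\mathcal Y^j$ consist of the functions $h_1$ with $\cosh(z/2)h_1\in H^j$, whose real part is odd in $z$ and whose imaginary part is even. The map

$$(\vartheta,h_1)\mapsto G(e^{i\vartheta T}S+h_1)$$

is smooth from $\mathbb R\times\mathcal Y^{4}$ to $\mathcal Y^2$, and smooth in $\varepsilon$. At $\varepsilon=0$ its derivative at the origin is $L_+\operatorname{Re}h_1+iL_-(\vartheta T^2+\operatorname{Im}h_1)$.

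The operator $L_+$ is invertible on odd functions. On nonzero transverse modes, $L_-$ is Fredholm, with kernel and cokernel spanned by $e_1s,e_2s$. The weight is harmless, because the Green functions at infinity decay at rate at least 1.

On the zero mode, an even solution of $L_-v=f$ is asymptotically affine in $|z|$. Subtracting a unique multiple of the homogeneous solution $zT-1$ makes it bounded, and its limit determines $\vartheta$. So this part is invertible too.

Prescribe the kernel component to be $-i\varepsilon As$, and solve the remaining equations by the implicit function theorem. By (6), the solution is $\Phi_A+O(\varepsilon^3)$. By (9), the two equations left over, divided by $\varepsilon^3$, read $dW(A)=O(\varepsilon)$, with a smooth remainder. They can be solved near the nondegenerate points $A_L$ and $A_R$.

The construction near $A_L$ also works among functions independent of $y$, so $\Psi_L$ is independent of $y$. Smoothness follows by elliptic regularity.

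To locate the zeros we use the following observation. Suppose that

$$\phi=T+i\varepsilon(1-As)+o(\varepsilon)\ \text{ in } C^1(|z|\le1),\qquad \|\eta\|_{L^\infty}=o(1).\tag{10}$$

Then $\phi$ has no zeros in $|z|\ge1$. In $|z|<1$, its real part vanishes on a graph that is $C^1$ close to $z=0$. On this graph, $\operatorname{Im}\phi/\varepsilon=1-A+o(1)$ in $C^1$. Hence (3) describes the whole zero set of $\phi$, up to a small $C^1$ deformation, uniformly for $A$ in compact subsets of either region. This proves (i).

**Global existence.** We use Barron's Strichartz estimate ([13], Theorem 1, with exponent $7/2$), applied on the rectangular double cover of $\Omega$:

$$\|e^{it\Delta/2}f\|_{L^{7/2}([0,1]\times\Omega)}\lesssim\|f\|_{H^{1/14}} .\tag{11}$$

From now on, implied constants are independent of $\varepsilon$, $t$ and $f_0$.

The drift term in (1) only translates the linear flow, and $W^{13/14,7/2}\subset L^\infty$. The usual contraction therefore solves for $\psi-\Psi_L$ in $C_tH^1\cap L_t^{7/2}L^\infty$, on a time that depends only on the $H^1$ norm. Higher regularity persists. The energy

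$$E=\tfrac12\int\big(|\nabla\psi|^2+(|\psi|^2-\rho)^2\big)$$

is conserved, and it bounds both $\|\nabla\psi\|$ and $\|\psi_t\|_{H^{-1}}$. The $H^1$ norm cannot blow up, so the solution is smooth and global.

**Trapping in the well.** Our expansion of the energy follows the treatment of the black soliton in [14]. Put

$$\phi=e^{-i\theta}\psi(x,y,z+\xi,t)=S+h,$$

and choose $\theta,\xi$ so that $(u,s^2)=(v,Ts^2)=0$. The implicit function theorem allows this while $\|h\|_H$ is small. Write $v=-Bs+v_1$, where $B=\varepsilon A$ and $v_1\perp e_1s,e_2s$. Set

$$Z=\|u\|_H+\|v_1\|_H+\|\eta\|+|B|^2 ,$$

and suppose for now that $Z$ is small. With $\bar h=\langle h\rangle$, we have

$$\|\bar h\|_H\lesssim Z,\qquad \|\tilde h\|_{H^1}\lesssim Z^{1/2},\qquad \big\||S+\bar h|^2-|S|^2\big\|=\big\|\langle\eta-|\tilde h|^2\rangle\big\|\lesssim Z .$$

The momentum

$$P=\int\operatorname{Im}(\psi^*\psi_z)-\rho\,\big[\arg\langle\psi\rangle\big]_{z=-\infty}^{z=\infty}$$

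is conserved modulo $2\pi\rho$. For $|z|\ge1$ write $S+\bar h=S\lambda e^{i\omega}$, with $\omega(\pm1)$ small. Integration by parts gives

$$\Pi:=P(\psi)-P(S)=-2\int s^2v_1+2\int\tilde u\tilde v_z+\mathcal R,$$

$$\mathcal R=\int\operatorname{Im}(\bar h^*\bar h_z)+[D]_{-\infty}^\infty,\qquad D=|S|^2(\lambda\sin\omega-\omega).$$

A direct calculation shows that, for $|z|\ge1$,

$$\operatorname{Im}(\bar h^*\bar h_z)+D_z=(\lambda^2-1)|S|^2\omega_z+s^2\big[2T(\lambda\sin\omega-\omega)+\varepsilon(2\lambda\cos\omega-1-\lambda^2)\big].$$

In this region $\|\lambda-1\|_{H^1}+\|\omega\|_H\lesssim Z$, and the square bracket is $O(\omega^2+(\lambda-1)^2)$. The integral over $|z|<1$ and the values $D(\pm1)$ are $O(Z^2)$. Hence $\mathcal R=O(Z^2)$. We always use this small representative of $\Pi$.

Consider the conserved quantity $F=2(E(\psi)-E(S))-2\varepsilon\Pi+\Pi^2$. Its linear terms cancel, leaving the exact formula

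$$F=\int\big(|\nabla h|^2-2s^2|h|^2+\eta^2\big)-4\varepsilon\int\tilde u\tilde v_z-2\varepsilon\mathcal R+\Pi^2 .\tag{12}$$

Thus

$$F=q(u)+\Big[q(v_1)+4\Big(\int s^2v_1\Big)^2\Big]+\|\eta\|^2-2\mu\varepsilon^2\langle B^2\rangle-4\varepsilon\int\tilde u\tilde v_z+O(\varepsilon Z^2+Z^{5/2}).\tag{13}$$

For functions of $z$ alone, taking $T$ as the variable gives

$$q(f)=\int_{-1}^1\big[(1-T^2)f_T^2-2f^2\big]\,dT .$$

This Legendre form has eigenvalues $-2,0,4,\dots$, and its first two eigenfunctions are $1$ and $T$. Combining this with the spectrum of $L_-$ on the other transverse modes, and with the orthogonality conditions, gives two bounds. First, the square bracket in (13) controls $\|v_1\|_H^2$. Second, $q(u)$ controls $\|u-u_0\|_H^2$ for some $u_0$ in the span of $T,e_1s,e_2s$.

The remaining directions are controlled by $\eta$. In $L^2(|z|<1)$,

$$\eta=2Tu_0+B^2s^2+O\big(\|u-u_0\|_H+\varepsilon Z^{1/2}+Z^{3/2}\big).$$

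Since $T^2$, $Ts$ and $s^2$ are linearly independent, the norm of $2Tu_0+B^2s^2$ controls $\|u_0\|_H+|B|^2$.

The last three terms of (13) are $O(\varepsilon^2Z+\varepsilon Z^{3/2}+Z^{5/2})$. Young's inequality now yields $F\ge Z^2/C-C\varepsilon^4$ for small $Z$.

Formula (12) does not use the orthogonality conditions, so we may insert (5) directly. This gives

$$F/\varepsilon^4=W(a_L,\delta)+O(\delta^4)+o(1)=W(A_L)-a_L(p-2\beta a_L)\delta^2+O(\delta^4)+o(1).\tag{14}$$

Initially $\theta$, $\xi$ and $Z$ are $O(\varepsilon^2)$, and $A=(a_L,\delta)+o(1)$. By continuity, $Z\lesssim\varepsilon^2$ for all time. With $u=\varepsilon^2U$ and $v_1=\varepsilon^2V$, this means that

$$|A|+\|U\|_H+\|V\|_H+\|\eta/\varepsilon^2\|\lesssim1\qquad\text{for all } t\ge0 .\tag{15}$$

Take any sequence of data and times with $\varepsilon\to0$, and pass to weak limits in (15). Then $\eta/\varepsilon^2\rightharpoonup\eta_2$, so the limit $U$ lies in $H^1$. The term $\int s^2U^2$ converges, by compactness. Drop the nonnegative bracket in (13). Lower semicontinuity gives

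$$\liminf F/\varepsilon^4\ge K(A,U)\ge W(A).$$

By (14), $W(A(t))$ therefore stays below $W(A_L)$ by a fixed amount. By (7), $b$ cannot vanish. Hence *for small $\varepsilon$, $A(t)$ remains forever in a fixed compact set $\mathcal D\subset\mathcal O$.*

**The motion in the well.** In terms of $u$ and $v$, equation (1) reads

$$-2v_t-2\dot\theta(T+u)+2\dot\xi v_z=\operatorname{Re}G(\phi),\tag{16}$$

$$2u_t-2\dot\theta(\varepsilon+v)-2\dot\xi(s^2+u_z)=\operatorname{Im}G(\phi).\tag{17}$$

By (6) and (15), $\|G\|_{H^{-1}}\lesssim\varepsilon^2$. For the term $\eta\phi$ we use that $\langle\phi\rangle$ is bounded in $L^\infty$ and $\tilde\phi$ in $L^4$. Testing (16) with $Ts^2,e_1s,e_2s$, and (17) with $s^2$, gives

$$\|\psi_t\|_{H^{-1}}+|\dot\theta|+|\dot\xi|\lesssim\varepsilon^2,\qquad |\dot A|\lesssim\varepsilon .\tag{18}$$

Let $\varepsilon\to0$ along any sequence, with arbitrary data (5) and arbitrary starting times $t_\varepsilon\ge0$. Use the slow time $\tau=\varepsilon(t-t_\varepsilon)$, and let primes denote $d/d\tau$. Along a subsequence, $A$ converges locally uniformly in $\tau$. The quantities $U$, $V$, $\eta/\varepsilon^2$, $\dot\theta/\varepsilon^2$ and $\dot\xi/\varepsilon^2$ converge weak-$*$. Call the last two limits $\theta_1$ and $\xi_1$.

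Dividing (16) and (17) by $\varepsilon^2$ gives, in the limit,

$$L_+(U-U_A)=2A's-2\theta_1T,\qquad L_-V=-2\xi_1s^2 .$$

Since $U\in H^1$ and $T\notin H^{-1}$, we have $\theta_1=0$. Consequently *the part of $U$ that is odd in $z$ equals $U_A$.* Moreover,

$$(U,es)=2m\langle A'e\rangle,\qquad m=(s,(\ell+1)^{-1}s)>0 .$$

Integrating the second limit equation against expanding cutoffs gives $2\xi_1=\int s^2V=-\frac12\lim\Pi/\varepsilon^2$. As $\Pi$ is conserved, *$\xi_1$ is constant.*

Now test (17) with $es$ and divide by $\varepsilon^3$. The term $((-\Delta-2s^2)v_1,es)$ vanishes exactly, and the $\dot\theta$ and $\dot\xi$ terms tend weakly to zero. In the limit, $2(U,es)'$ equals the left side of (9), which involves only the odd part of $U$. Every limit therefore solves

$$4m\,a''=-W_a,\qquad 8m\,b''=-W_b,\qquad A\in\mathcal D,\quad |A'|\le C .\tag{19}$$

By (8),

$$4m(ab'-ba')'=b(a^2-b^2)(p-2\beta a).$$

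The right side has a positive lower bound on $\mathcal D\cap\{a\ge2b\}$, whereas $ab'-ba'$ is bounded. So there is a fixed $\tau_1$ such that no solution of (19) has $a\ge2b$ throughout $[0,\tau_1]$. By compactness, the same holds for the true amplitude when $\varepsilon$ is small.

Initially $a-2b>1$, provided $2\delta<a_L-1$. Let $b_0\in(0,1)$ be a lower bound for $b$ on $\mathcal D$. At some $t\le\tau_1/\varepsilon$ we then have

$$a-2b=1-b_0,\qquad a+2b\ge1+3b_0 .\tag{20}$$

This point lies in the ring region of (3).

We also need a rigidity property: *a solution of (19) with $N$ constant on an interval equals $A_R$ there.* Indeed, $N''=0$ gives $4m(a'^2+2b'^2)=aW_a+bW_b$. Since $2m(a'^2+2b'^2)+W$ is conserved, the polynomial $aW_a+bW_b+2W$ is constant along the orbit.

This polynomial is not constant on the ellipse $N=\text{const}$, because its part odd in $a$ is $-5pab^2$. It therefore takes each value only finitely often there. The orbit is thus an equilibrium, and so it is $A_R$.

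**The emission of sound.** The system (19) is conservative, so relaxation must come from an effect that it omits. Simulations point to sound [15]. We capture it by Lighthill's device [16] of writing the exact conservation laws as a forced wave equation. Let

$$n=\langle|\psi|^2\rangle-\rho,\qquad J=\langle\operatorname{Im}\psi^*\psi_z\rangle,\qquad Q=\big\langle|\psi_z|^2+\tfrac12(|\psi|^2-\rho)^2\big\rangle-\tfrac14n_{zz}.$$

Equation (1) implies

$$(\partial_t-\varepsilon\partial_z)n+J_z=0,\qquad(\partial_t-\varepsilon\partial_z)J+\rho n_z=-Q_z .$$

With $c=\sqrt\rho$, $c_1=c-\varepsilon$ and $r=cn+J$, these combine into $r_t+c_1r_z=-Q_z$.

For the soliton, $r=-(c+\varepsilon)s^2$ and $Q=s^2$. Subtract these profiles, centred at $\xi(t)$, and denote the remainders of $r$ and $n$ by $r_1$ and $n_1$. We obtain the exact equation

$$(\partial_t+c_1\partial_z)r_1=-\partial_z\big[\varepsilon^2\sigma(z-\xi,t)+Q_1-\tfrac14\partial_z^2n_1\big],\tag{21}$$

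where

$$\sigma=\big\langle2s^2U_z+A^2s^2T^2+2\varepsilon AsTV_z-s^2\eta/\varepsilon^2\big\rangle+(c+\varepsilon)s^2\dot\xi/\varepsilon^2 .$$

Up to the shift by $\xi$, the other quantities are

$$Q_1=\langle u_z^2+v_{1z}^2+\tfrac12\eta^2\rangle,\qquad n_1=\langle\eta\rangle,$$

$$r_1=cn_1+\operatorname{Im}(\langle\phi\rangle^*\bar h_z)-s^2\langle v\rangle+\langle\tilde u\tilde v_z-\tilde v\tilde u_z\rangle .$$

By (15) and (18), at all times,

$$\int e^{|z|/2}|\sigma|\,dz\lesssim1,\quad \|Q_1\|_{L^1}\lesssim\varepsilon^4,\quad\|n_1\|\lesssim\varepsilon^2,\quad r_1=O_{L^2}(\varepsilon^2)+O_{L^1}(\varepsilon^3).\tag{22}$$

The strength of the source is $\Sigma(t)=\int\sigma\,dz$. Its weak limit in slow time involves only the odd part $U_A$ of $U$, whose mean is $-Nzs^2/2$. Since $\int zTs^4=1/3$, the first, second and fourth terms of $\sigma$ contribute $-2N/3$, $2N/3$ and $-N$. The third tends to zero, and the last contributes the constant $2\xi_1$. Thus, along every sequence considered above,

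$$\Sigma\rightharpoonup-N(\tau)+\text{const}.\tag{23}$$

Divide time into windows $[t_j,t_{j+1}]$, with $t_j=j/\varepsilon$. Given $\gamma_1>0$, call a window *active* if $|A-A_R|\ge\gamma_1$ somewhere in it. Let $\mathcal E$ be the union of the active windows.

The solutions of (19) on $[0,1]$ with $\max|A-A_R|\ge\gamma_1$ form a compact subset of $C[0,1]$. By the rigidity property, $N$ is nonconstant for each of them. Each therefore admits an $f\in C_c^\infty(0,1)$ with $-\int f'N\,d\tau>2$. This condition is open, so a finite family of such $f$ serves for all of them.

It follows that, for small $\varepsilon$, every active window has an $f_j$ in this finite family with

$$\int_0^1f_j'(\tau)\,\Sigma(t_j+\tau/\varepsilon)\,d\tau\ge1 .\tag{24}$$

Otherwise a sequence of offending windows would have a limit that contradicts (23).

Let $I$ be an interval of length at most $2\varepsilon^{-3}$ made up of whole windows, of which $\nu\ge1$ are active. Summing over these, put

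$$\zeta(z,t)=\sum_jf_j\Big(\varepsilon(t-t_j)-\frac{\varepsilon}{c_1}\big(z-\xi(t_j)\big)\Big).$$

Then $\zeta_t+c_1\zeta_z=0$. By (18), the arguments for consecutive $j$ differ by $1+O(\varepsilon^2)$, so at most two terms overlap. Hence, for $0\le l\le3$,

$$\|\partial_z^l\zeta\|_{L^\infty}\lesssim\varepsilon^l,\qquad\|\partial_z^l\zeta\|\lesssim\varepsilon^l(\nu/\varepsilon)^{1/2}.$$

Multiplying (21) by $\zeta$ and integrating gives

$$\varepsilon^2\int_I\!\int\sigma(z-\xi,t)\,\zeta_z=\Big[\int r_1\zeta\Big]_{\partial I}-\int_I\!\int Q_1\zeta_z+\frac14\int_I\!\int n_1\zeta_{zzz}.\tag{25}$$

By (22), the first and third terms on the right are $O(\varepsilon^2(\nu/\varepsilon)^{1/2})$, and the second is $O(\varepsilon^2)$.

On the left, with $\tau=\varepsilon(t-t_j)$, the contribution of window $j$ is

$$-\frac{\varepsilon^2}{c_1}\iint\sigma(z,t)\,f_j'\Big(\tau-\frac\varepsilon{c_1}\big(z+\xi(t)-\xi(t_j)\big)\Big)\,dz\,d\tau .$$

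Here $|\xi(t)-\xi(t_j)|\lesssim\varepsilon|\tau|$. For $|\tau|\le2$, replacing the argument of $f_j'$ by $\tau$ changes the double integral by $O(\varepsilon)$. For $|\tau|>2$, the integrand vanishes unless $|z|\ge|\tau|/(4\varepsilon)$, so this part is exponentially small by (22).

By (24), each active window thus contributes at most $-\varepsilon^2/2$. Equation (25) becomes $\nu\lesssim(\nu/\varepsilon)^{1/2}$, that is,

$$\nu\lesssim1/\varepsilon,\qquad|\mathcal E\cap I|\lesssim\varepsilon^{-2}.$$

Outside $\mathcal E$, (15) gives $\|\phi-\Psi_R\|_H\lesssim\gamma_1\varepsilon+\varepsilon^2$. Choosing $\gamma_1$ small proves (iii).

**The vortex lines themselves.** Closeness in energy does not determine a zero set, so it remains to verify (10) for $t\le\varepsilon^{-9/4}$. We use an energy for the time derivative, in the manner of [17].

The function $w=\psi_t$ solves $2iw_t=G'(\psi)w$. Hence

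$$\frac d{dt}\big(G'(\psi)w,w\big)=12\int\operatorname{Re}(\psi^*w)\,|w|^2 .\tag{26}$$

By (5) and (6), $\|w(0)\|_{H^1}\lesssim\varepsilon^2$. We work on the maximal interval on which $\|w\|_{H^1}\le1$.

The energy bounds $\psi$ in $L^6$ on every slab of unit length. Elliptic regularity for $G(\psi)=2iw$ then bounds it in $H^2$, and next in $H^3$, on such slabs. So $\|\psi\|_{C^1}\lesssim1$.

Put $Y^2=(G'(\psi)w,w)+C_1\varepsilon^4$. Use (18) and $\|w\|^2\le\|w\|_{H^{-1}}\|w\|_{H^1}$. For a large fixed $C_1$, these give

$$\varepsilon^2+\|w\|_{H^1}\lesssim Y,\qquad Y(0)\lesssim\varepsilon^2 .$$

The potentials in the equation for $w$ are bounded in $C^1$, so they act boundedly on $H^{1/9}$. Apply Duhamel's formula and (11), and interpolate between $L^2$ and $L^{7/2}$. For $t\le t'\le t+1$ this gives

$$\|w\|^3_{L^3([t,t']\times\Omega)}\lesssim\|w(t)\|_{H^{1/9}}^3\le\|w(t)\|_{H^{-1}}^{4/3}\|w(t)\|_{H^1}^{5/3}\lesssim\varepsilon^{8/3}Y(t)^{5/3}.$$

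By (26), $Y(t')^2\le Y(t)^2+C\varepsilon^{8/3}Y(t)^{5/3}$. Concavity then gives $Y(t')^{1/3}\le Y(t)^{1/3}+C\varepsilon^{8/3}$. Thus

$$\|w(t)\|_{H^1}\lesssim\varepsilon^2(1+\varepsilon^2t)^3\lesssim\varepsilon^{5/4}\qquad\text{for } t\le\varepsilon^{-9/4}.$$

In particular, the assumption $\|w\|_{H^1}\le1$ holds throughout this range.

Finally,

$$\nabla\eta=2(T+u)\nabla u+2(\varepsilon+v)\nabla v+2u\nabla T .$$

By (15) and the $C^1$ bound, this gives $\|\eta\phi\|_{H^1}\lesssim\varepsilon^2$. Solving (6) for $\Delta(u+iv_1)$, first in $L^2$ and then in $H^1$, we obtain

$$\|\nabla(u+iv_1)\|_{H^2}\lesssim\varepsilon^2+\|w\|_{H^1}\lesssim\varepsilon^{5/4}.$$

With (15) and Sobolev embedding, this is the first condition in (10). The second holds because $\eta$ is bounded in $C^1$ and small in $L^2$. Statement (ii) now follows from (3) and (20). Statement (iv) follows from $|A-A_R|<\gamma_1$, with $\gamma_1$ small. This completes the proof. ∎

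Feynman's changeover from a travelling pair to a travelling ring thus takes place in the NLS, and equation (4) says which ring a given pair selects. In polar coordinates $(R,\varphi)$,

$$A_R/a_R=3J_0(R)-6J_6(R)\cos6\varphi+\dots$$

The second term is below $0.03$ for $R\le2.4$. The ring is therefore nearly circular, with radius given approximately by $3a_RJ_0(R)=1$. In the units of [4], the half-separation of the initial lines tends to $\sqrt2\arccos(1/a_L)$. The theorem covers all values up to $1.77$, including the value $1.75$ used there.

The result has limits. Our pair and ring are slow travelling waves of a channel just wider than the instability threshold of the dark soliton, and they lie in a sheet of depleted density. They are not the free-space solutions of [2], and the corresponding statement for those is not proved here. We have imposed two reflection symmetries, and $\varepsilon_0$ depends on the size $\delta$ of the bend. We have also bounded only the measure of the exceptional times. Showing that they form a single initial transient would require control of the short-wave sound that may linger near the ring.
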